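\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{exam}{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\bI}{\boldsymbol{I}}
\newcommand{\bJ}{\boldsymbol{J}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\NF}{NF}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{An Algebraic Approach to\\ Secret Sharing for Perfect Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The problem of sharing a secret among the edges of $K_{n,n}$, so that exactly the subgraphs with a perfect matching can recover it, is studied. For linear schemes, the work of Pitassi and Robere gives a lower bound of $n^{\Omega(\log n)}$ on the ratio of share size to secret size. We show that the optimal ratio is $2^{\Theta(n)}$. This holds over every field and for secrets of any length, and it extends to schemes over arbitrary finite abelian groups. We first view a scheme as a family of lattice partitions and bound its share size through the Smith normal form of an integer matrix. We then build a suitable matrix by encoding the pigeonhole principle into matchings between the points and lines of a grid. As an application, we determine the monotone span program size of bipartite perfect matching up to the constant in the exponent.
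\end{abstract}

\section{Introduction}

Secret sharing was introduced by Shamir \cite{Sha79} and Blakley \cite{Bla79}, and was extended to general access structures in \cite{ISN87}. A dealer hands a share to each party, so that authorized sets of parties can recover a secret while the other sets learn nothing. Most known schemes are linear, and linear schemes whose secret is one field element are equivalent to monotone span programs \cite{KW93,Bei11}. A basic access structure whose cost has remained open is \emph{perfect matching} \cite{Bei11}. Its parties are the edges of a graph, and a set is authorized if it contains a perfect matching.

Matching is known to be hard in other monotone models. Razborov \cite{Raz85} proved a superpolynomial bound for circuits, which was recently raised to $2^{n^{\Omega(1)}}$ \cite{CGRSS25}, and Raz and Wigderson \cite{RW92} proved a bound of $2^{\Omega(n)}$ for formulas. These results do not transfer to secret sharing, because span programs can be superpolynomially smaller than monotone circuits \cite{BGW99}. Pitassi and Robere \cite{PR18} obtained exponential bounds for span programs over every field, using functions tailored to their method. For matching, however, the best bound that we know of is $n^{\Omega(\log n)}$, which follows from their result on directed connectivity.

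There is also reason to look beyond fields, since schemes over abelian groups can outperform linear ones \cite{JK21}. We therefore ask: \emph{How large must the shares be for perfect matching, if the dealer may work in any finite abelian group?}

We show that the answer is $2^{\Theta(n)}$ times the size of the secret. Our starting point is an idea from the work of Feng, Silva and Kschischang \cite{FSK10} on physical-layer network coding. They treat a lattice partition as a module over a principal ideal domain. Integer combinations of lattice points then carry the same combinations of their labels, and the Smith normal form exposes the structure of the labels. We regard the secret and the shares as different labels of one lattice point. Counting the labels of many integer combinations gives a rank bound that requires no vector space structure.

The main work is to find a matrix for this bound. We construct one from a signed integer measure that locally appears to place $2m$ pigeons into $m$ holes. The connection to matching is made by a gadget on the points and axis-parallel lines of a grid. In this gadget, the choice of a pigeon or a hole is the direction in which two grid points differ.

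The resulting bound holds even on a graph of bounded degree, so it is exponential in the number of parties. We are not aware of an earlier superpolynomial bound for abelian schemes for any access structure. We also recover the theorem of Raz and Wigderson, and determine the cost of protecting only against small violations of Hall's condition.

Our results do not cover unrestricted nonlinear schemes, for which the published lower bounds are only polynomial \cite{Csi97,Wil26}. No attempt is made to optimize constants.

\section{Secret Sharing for Perfect Matching}

\subsection{Problem Formulation}

In an abelian scheme, the secret and the shares are homomorphic images of a uniform element of a finite abelian group. Every such group is a lattice partition $\Lambda/\Lambda'$, so the definition may be given as follows.

\begin{defi}[Abelian Schemes]
An \emph{abelian scheme} on a set $E$ of parties consists of a lattice $\Lambda$ and sublattices of finite index $\Lambda_0\neq\Lambda$ and $\Lambda_e$, $e\in E$. Let $\Lambda'$ be their intersection. The dealer draws $\lambda+\Lambda'$ uniformly from $\Lambda/\Lambda'$. The secret is $\lambda+\Lambda_0$, and the share of $e$ is $\lambda+\Lambda_e$. The \emph{cost} of the scheme is
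\[
\sigma=\frac{\sum_{e\in E}\log|\Lambda:\Lambda_e|}{\log|\Lambda:\Lambda_0|}.
\]
\end{defi}

For $B\subseteq E$, let $\Lambda_B=\bigcap_{e\in B}\Lambda_e$, with $\Lambda_\emptyset=\Lambda$. The shares of $B$ reveal exactly the coset $\lambda+\Lambda_B$. Thus $B$ \emph{recovers} the secret if and only if
\begin{equation}\label{eq:correct}
\Lambda_B\subseteq\Lambda_0,
\end{equation}
and $B$ \emph{learns nothing} if and only if
\begin{equation}\label{eq:private}
\Lambda_B+\Lambda_0=\Lambda.
\end{equation}

\begin{exam}\label{ex:linear}
A \emph{linear scheme} over a field $\FF$ is given by a finite-dimensional $\FF$-space $\Lambda$ and subspaces $\Lambda_0\ne\Lambda$ and $\Lambda_e$. Recovery and privacy are defined by (\ref{eq:correct}) and (\ref{eq:private}), and codimension replaces the logarithm of the index. For finite $\FF$, this is an abelian scheme. The secret may have any dimension, so multi-linear schemes are included.

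A \emph{monotone span program} over $\FF$ assigns row vectors to the parties, and accepts $B$ if the rows of $B$ span a fixed nonzero target vector. Its size is the number of rows. Let $\Lambda_e$ be the common kernel of the rows of $e$, and let $\Lambda_0$ be the kernel of the target. Accepted sets satisfy (\ref{eq:correct}), rejected sets satisfy (\ref{eq:private}), and the cost is at most the size.
\end{exam}

\begin{exam}\label{ex:dealer}
Let the secret range over a finite abelian group, and let the shares lie in finite abelian groups. Suppose that the dealer is arbitrary, but that authorized sets always reconstruct by applying a homomorphism. Consider the group generated by all tuples (secret, shares) that the dealer can output. The reconstruction identities hold on this group, which gives (\ref{eq:correct}). If $B$ learns nothing, then for every secret $s$ there are outputs with secrets $s$ and $0$ that agree on $B$. Their differences give (\ref{eq:private}). We obtain an abelian scheme with the same secrets and no larger shares, so our bounds cover such dealers as well.
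\end{exam}

A scheme on the edges of $K_{n,n}$ \emph{realizes perfect matching} if every edge set containing a perfect matching recovers the secret, and every other edge set learns nothing. Our main result is the following.

\begin{thm}\label{thm:main}
There are constants $\gamma,\epsilon,D>0$ such that, for all sufficiently large $n$, some spanning subgraph $G$ of $K_{n,n}$ of maximum degree at most $D$ has the following property. Consider an abelian scheme, or a linear scheme over any field, on the edges of $G$. Suppose that every perfect matching of $G$ recovers the secret, and that every edge set with no matching larger than $(1-\epsilon)n$ learns nothing. Then $\sigma\ge 2^{\gamma n}$.

In particular, the least cost of realizing perfect matching on $K_{n,n}$ is $2^{\Theta(n)}$, both for abelian schemes and for linear schemes over any given field.
\end{thm}

\subsection{Pitassi-Robere's Approach}

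The known bounds for explicit functions rest on Razborov's rank method \cite{Raz90}, which was applied to span programs by G\'al \cite{Gal01} and to multi-linear schemes in \cite{BBPT14}. One seeks a matrix of large rank, indexed by authorized and unauthorized sets, in which the submatrix associated with each party has small rank.

In \cite{RPRC16,PR17,PR18}, such matrices are obtained by composing an unsatisfiable formula with a two-party gadget. The ratio of ranks is governed by the Nullstellensatz degree of the formula, whose dual certificate is called a design \cite{Bus98}. De Rezende \emph{et al.} \cite{dR20} showed that any gadget of large rank, such as equality, may be used.

The matrix below is a variant of their matrix for equality. Two further steps are needed for our purpose. The composed formula must be embedded into matching, and the argument must be carried out over $\ZZ$.

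\section{An Algebraic Approach to Lower Bounds}

\subsection{Preliminaries}

We recall the Smith normal form and its effect on finite abelian groups.

\begin{thm}[\cite{DF04}]\label{thm:smith}
Let $\bA$ be an integer matrix of rank $r$ over $\QQ$. There are matrices $\boldsymbol{U},\boldsymbol{V}$, invertible over $\ZZ$, such that the only nonzero entries of $\boldsymbol{U}\bA\boldsymbol{V}$ are positive diagonal entries $d_1\mid d_2\mid\cdots\mid d_r$.
\end{thm}

Let $u(\bA)$ be the number of $d_i$ equal to $1$. Modulo a prime $q$, the rank of $\bA$ is the number of $d_i$ not divisible by $q$. The divisibility relations therefore give
\begin{equation}\label{eq:u}
u(\bA)=\min_{q\text{ prime}}\rank_{\FF_q}\bA.
\end{equation}

A matrix $\bA\in\ZZ^{X\times Y}$ maps $W^Y$ to $W^X$ for any finite abelian group $W$. Since $\boldsymbol{U}$ and $\boldsymbol{V}$ act as automorphisms, the image is isomorphic to $d_1W\oplus\cdots\oplus d_rW$. Hence
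\begin{equation}\label{eq:image}
|W|^{u(\bA)}\le|\bA W^Y|\le|W|^{\rank_\QQ\bA}.
\end{equation}
Likewise, if $W$ is a finite-dimensional vector space, then $\dim\bA W^Y$ lies between $u(\bA)\dim W$ and $(\rank_\QQ\bA)\dim W$.

\subsection{Generalized Rank Bound}

Fix an abelian scheme. Let $\pi_x$, $x\in X$, be sets that recover the secret, and let $B_y$, $y\in Y$, be sets that learn nothing, where $X$ and $Y$ are finite. Given $\bA\in\ZZ^{X\times Y}$, let $\bA_e$ be its submatrix with rows $\{x:e\in\pi_x\}$ and columns $\{y:e\notin B_y\}$.

For each $y$, choose a lattice point $\kappa_y\in\Lambda_{B_y}$, and form the integer combinations
\[
\lambda_x=\sum_{y\in Y}\bA(x,y)\,\kappa_y,\qquad x\in X.
\]
Their labels define homomorphisms on $\bigoplus_y\Lambda_{B_y}$, namely
\[
\Phi_0(\kappa)=(\lambda_x+\Lambda_0)_{x\in X},\quad
\Phi_e(\kappa)=(\lambda_x+\Lambda_e)_{x:\,e\in\pi_x}.
\]

By (\ref{eq:private}), the tuple $(\kappa_y+\Lambda_0)_y$ ranges over all of $(\Lambda/\Lambda_0)^Y$. So (\ref{eq:image}) gives
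\[
|\im\Phi_0|\ge|\Lambda:\Lambda_0|^{u(\bA)}.
\]
If $e\in B_y$, then $\kappa_y\in\Lambda_e$. Thus $\Phi_e(\kappa)$ is the image under $\bA_e$ of $(\kappa_y+\Lambda_e)_{y:\,e\notin B_y}$, and (\ref{eq:image}) gives
\[
|\im\Phi_e|\le|\Lambda:\Lambda_e|^{\rank_\QQ\bA_e}.
\]
Finally, if $\Phi_e(\kappa)=0$ for all $e$, then $\lambda_x\in\Lambda_{\pi_x}\subseteq\Lambda_0$ for all $x$ by (\ref{eq:correct}). So $\bigcap_e\ker\Phi_e\subseteq\ker\Phi_0$, and $|\im\Phi_0|\le\prod_e|\im\Phi_e|$. The same three steps apply to a linear scheme, with dimensions in place of logarithms of sizes. This proves the next theorem.

\begin{thm}\label{thm:rank}
For every abelian or linear scheme, and every integer matrix $\bA$ as above,
\[
u(\bA)\le\sigma\cdot\max_{e}\rank_\QQ\bA_e.
\]
\end{thm}

\subsection{Integer Designs}\label{sec:design}

We next construct the signed measure from which $\bA$ will be built. The method is the local reduction of Alekhnovich and Razborov \cite{AR03}; see also \cite{MN15} for pigeonhole principles and \cite{CGP25} for its use over the integers. We give the full argument, since we need integer coefficients.

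Fix an integer $t\ge1$, and let
\[
m=40000(t+1),\qquad r=10(t+1)=m/4000.
\]
We use a bipartite graph $H$ whose \emph{nodes} are $2m$ \emph{pigeons} and $m$ \emph{holes}. Neighborhoods in $H$ are denoted by $N(\cdot)$. A \emph{unique neighbor} of a set $I$ of pigeons is a hole adjacent to exactly one member of $I$.

\begin{prop}\label{prop:expander}
There is such a graph $H$, with pigeon degrees between $1$ and $5$ and hole degrees between $1$ and $10$, in which every set $I$ of at most $r$ pigeons has at least $|I|$ unique neighbors.
\end{prop}

\begin{IEEEproof}
Take five independent, uniformly random two-to-one maps from the pigeons onto the holes, and join each pigeon to its images. The degree bounds hold. One such map sends a given set of $s$ pigeons into a given set of $3s$ holes with probability at most $(3s/m)^s$. So, for $1\le s\le r$, the probability that some $s$ pigeons have fewer than $3s$ neighbors is at most
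\[
\binom{2m}{s}\binom{m}{3s}\Big(\frac{3s}{m}\Big)^{5s}
\le\Big(\frac{18\,\mathrm{e}^4s}{m}\Big)^s\le4^{-s}.
\]
These bounds sum to less than $1$, so some outcome has $|N(I)|\ge3|I|$ whenever $|I|\le r$. At most $5|I|$ edges leave $I$, so at least $2|N(I)|-5|I|\ge|I|$ of its neighbors are unique.
\end{IEEEproof}

Fix such an $H$. A \emph{choice vector} $z$ assigns to every node $j$ a neighbor $z_j\in N(j)$. Pigeon $p$ is \emph{accepted} if the hole $z_p$ chooses $p$. No choice vector has all pigeons accepted. For an integer-valued function $\mu$ on choice vectors, let $\mu\{F\}$ denote its sum over the vectors satisfying a condition $F$.

\begin{defi}[Integer Designs]
We call $\mu$ an \emph{integer design of order $t$} if $\sum_z\mu(z)=1$ and
\begin{equation}\label{eq:design}
\mu\{z_p=h,\ z_h\ne p,\ z_Q=a\}=0
\end{equation}
for every pigeon $p$, every $h\in N(p)$, every set $Q$ of fewer than $t$ nodes, and every $a\in\prod_{j\in Q}N(j)$.
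\end{defi}

Integrality will come from a known property of the lexicographic order (cf.\ \cite{FRR06}). Order the multilinear monomials in $\xi_1,\dots,\xi_b$ so that, of two monomials, the larger contains the highest-indexed variable on which they differ. A monomial is \emph{standard} for $\Omega\subseteq\{0,1\}^b$ if, as a function on $\Omega$, it is not a rational combination of smaller monomials. The standard monomials form a basis of $\QQ^\Omega$. The expansion of a function in this basis is its \emph{normal form}.

\begin{prop}\label{prop:lex}
The normal form of an integer-valued function on $\Omega$ has integer coefficients.
\end{prop}

\begin{IEEEproof}
We use induction on $b$, the case $b=0$ being trivial. Let $\Omega_\cup$ and $\Omega_\cap$ consist of those $w\in\{0,1\}^{b-1}$ for which at least one, respectively both, of $(w,0)$ and $(w,1)$ lie in $\Omega$.

A monomial that is standard for $\Omega_\cup$ is standard for $\Omega$, because no smaller monomial contains $\xi_b$. If $v$ is standard for $\Omega_\cap$, then $\xi_bv$ is standard for $\Omega$. Otherwise, we could write $\xi_bv$ in terms of smaller monomials and subtract the values at $(w,0)$ from those at $(w,1)$. This would express $v$ on $\Omega_\cap$ through smaller monomials.

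Now let $f$ be integer-valued on $\Omega$. By induction, the normal form $g$ of $f(w,1)-f(w,0)$ on $\Omega_\cap$ has integer coefficients. On $\Omega$, the function $f-\xi_bg$ is integer-valued and depends only on $w\in\Omega_\cup$. Its normal form $g'$ on $\Omega_\cup$ therefore has integer coefficients. The normal form of $f$ is $g'+\xi_bg$.
\end{IEEEproof}

\begin{prop}\label{prop:design}
The graph $H$ has an integer design of order $t$.
\end{prop}

\begin{IEEEproof}
Give each node $j$ four bits, which encode $z_j$ through a fixed surjection $\{0,1\}^4\to N(j)$. Index all the bits in any order. For a set $I$ of pigeons, let $\Sol(I)$ be the set of assignments to all bits in which every pigeon of $I$ is accepted. Let $\NF_I$ denote the normal form on $\Sol(I)$.

\emph{Step 1: removing a pigeon.} Let $f$ depend only on the bits of a node set $Q$. Suppose that $p\in I\setminus Q$ has a neighbor $h\notin Q\cup N(I')$, where $I'=I\setminus\{p\}$. We claim that
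\begin{equation}\label{eq:peel}
\NF_I(f)=\NF_{I'}(f).
\end{equation}
Let $\rho$ overwrite the bits of $p$ and $h$ with constants encoding $z_p=h$ and $z_h=p$. Acceptance of the pigeons of $I'$ does not depend on these bits. So $\rho$ maps $\Sol(I')$ into $\Sol(I)$.

Let $v$ be a monomial that avoids the bits of $p$ and $h$ and is not standard for $\Sol(I)$. Then $v=\sum_ic_iv_i$ on $\Sol(I)$, with all $v_i<v$. Composing with $\rho$ gives $v=\sum_ic_i(v_i\circ\rho)$ on $\Sol(I')$. Each $v_i\circ\rho$ is zero or a divisor of $v_i$. In the latter case, it is smaller than $v$ and avoids the bits of $p$ and $h$.

All monomials of $f$ avoid these bits. Rewriting repeatedly, we find that $f$ agrees on $\Sol(I')$ with a combination of monomials standard for $\Sol(I)$. Since $\Sol(I)\subseteq\Sol(I')$, these monomials are also standard for $\Sol(I')$. The combination is thus the normal form on both sets, which proves (\ref{eq:peel}).

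\emph{Step 2: closures.} Let $|Q|\le t+1$. Call a set $I$ of pigeons \emph{$Q$-stuck} if every $p\in I\setminus Q$ satisfies
\[
N(p)\subseteq Q\cup N(I\setminus\{p\}).
\]
A union of $Q$-stuck sets is $Q$-stuck. Each unique neighbor of a $Q$-stuck set lies in $Q$ or is adjacent to a pigeon of $Q$. By Proposition~\ref{prop:expander}, a $Q$-stuck set of size at most $r$ therefore has size at most $5|Q|\le r/2$. It follows that the $Q$-stuck sets of size at most $r$ are closed under union. Let $\cl(Q)$ be the largest of them.

The set $\cl(Q)$ contains every pigeon of $Q$, and $\cl(\emptyset)=\emptyset$. If $Q\subseteq Q'$ and $|Q'|\le t+1$, then $\cl(Q)$ is $Q'$-stuck, so $\cl(Q)\subseteq\cl(Q')$.

Suppose that $\cl(Q)\subsetneq I$ and $|I|\le r$. Then $I$ is not $Q$-stuck, so it contains a pigeon $p$ as in Step~1. This pigeon is not in $\cl(Q)$, because $\cl(Q)$ is $Q$-stuck. Removing such pigeons one at a time from $\cl(Q')$, we obtain
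\begin{equation}\label{eq:local}
\NF_{\cl(Q')}(f)=\NF_{\cl(Q)}(f)
\end{equation}
whenever $f$ depends only on the bits of $Q$.

\emph{Step 3: the design.} Define a linear functional $\mathcal{L}$ on functions of the bits by giving its values on monomials. Let $Q$ be the set of nodes whose bits occur in the monomial $v$. If $|Q|\le t+1$, let $\mathcal{L}(v)$ be the constant term of $\NF_{\cl(Q)}(v)$. Otherwise, let $\mathcal{L}(v)=0$. Then $\mathcal{L}(1)=1$. Integer-valued functions on the cube are integer combinations of monomials, so $\mathcal{L}$ takes integer values on them by Proposition~\ref{prop:lex}.

Let $\mu(z)$ be the value of $\mathcal{L}$ on the indicator that the bits encode $z$. Then $\mu$ is integer-valued and sums to $1$. Let $f$ be the indicator of the condition in (\ref{eq:design}). It depends only on the bits of $Q'=Q\cup\{p,h\}$, and $|Q'|\le t+1$. Applying (\ref{eq:local}) to each monomial of $f$ shows that $\mathcal{L}(f)$ is the constant term of $\NF_{\cl(Q')}(f)$. But $p\in\cl(Q')$, so $f$ vanishes on $\Sol(\cl(Q'))$. Hence $\mathcal{L}(f)=0$, which is (\ref{eq:design}).
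\end{IEEEproof}

\subsection{Encoding into Matchings}\label{sec:encode}

We now turn $H$ into an instance of perfect matching. Fix an integer $L\ge2$, let $c=10L^{10}$, and let $n\ge m(3c+10)$. Write $k_j=|N(j)|$ and $M=\sum_jk_j=2|E(H)|\le20m$.

Each node $j$ receives the grid $[L]^{N(j)}$, which has one coordinate for each neighbor. A \emph{line in direction} $a\in N(j)$ consists of $L$ grid points that agree outside coordinate $a$. Thus $k_j$ lines pass through each point. The \emph{star} of a point $x_j$ is the set of points that differ from it in exactly one coordinate. We will use two properties of the star.

\begin{itemize}
\item[(S1)] A point of the star lies on exactly $k_j-1$ lines that miss $x_j$.
\item[(S2)] A line that misses $x_j$ contains at most one point of the star.
\end{itemize}

Property (S1) holds because exactly one line joins the point to $x_j$. For (S2), let the line have direction $a$. All of its points differ from $x_j$ in some coordinate other than $a$, so a star point on it must agree with $x_j$ in coordinate $a$.

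Both the matchings and the unauthorized sets will be indexed by tuples of grid points:
\[
X=Y=\prod_j[L]^{N(j)}=[L]^M.
\]

\subsubsection{Construction of the vertices}
Each node $j$ has a \emph{block} of vertices with two sides. The \emph{line side} has one vertex for each line of the grid, and is padded with fillers to size $c+k_j$. The \emph{point side} has $k_j-1$ copies of each grid point, and is padded to size $c$. For a pigeon, the line side is placed on the left and the point side on the right. For a hole, the sides are reversed.

This gives $3mc+|E(H)|\le n$ vertices on the left, and the same number on the right. We add spare pairs, each with one left and one right vertex, until there are $n$ on each side.

\subsubsection{Construction of the matchings}
For $x\in X$, the perfect matching $\pi_x$ has three kinds of edges.

\begin{itemize}
\item \emph{Links.} For each edge $ph$ of $H$, match the line through $x_p$ in direction $h$ to the line through $x_h$ in direction $p$.
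\item \emph{Star edges.} For each node $j$ and each point $w$ in the star of $x_j$, match the $k_j-1$ copies of $w$ to the $k_j-1$ lines through $w$ that miss $x_j$.
\item \emph{Remaining edges.} Match the unused vertices arbitrarily within each block, and match the spare pairs.
\end{itemize}

The links use each line through $x_j$ exactly once, leaving $c$ vertices on each side of block $j$. By (S1) and (S2), the star edges are well defined and disjoint. They use equally many vertices on the two sides, so the last step is possible.

Let $G=\bigcup_x\pi_x$. Apart from the spare pairs, its edges stay within a block or join blocks adjacent in $H$. So $G$ has maximum degree at most $11(c+10)$.

\subsubsection{Construction of the unauthorized sets}
For $y\in Y$, \emph{mark} in each block $j$ the $k_j$ lines through $y_j$ and the $k_j-1$ copies of $y_j$. Let $S_y$ and $T_y$ be the sets of marked vertices on the left and on the right. Each pigeon contributes $+1$ to $|S_y|-|T_y|$, and each hole contributes $-1$. Thus
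\begin{equation}\label{eq:hall}
|S_y|-|T_y|=m,\qquad|S_y|\le M.
\end{equation}
Let $B_y$ consist of all edges of $G$ except those joining $S_y$ to a vertex outside $T_y$. In $B_y$, all neighbors of $S_y$ lie in $T_y$. So $B_y$ has no matching larger than $n-m$.

\subsubsection{Construction of the matrix}
Call $(x,y)$ \emph{adjacent} if $y_j$ lies in the star of $x_j$ for every $j$. An adjacent pair determines a choice vector $z(x,y)$, whose entry $z_j$ is the coordinate in which $x_j$ and $y_j$ differ. The next proposition is the purpose of the gadget.

\begin{prop}\label{prop:gadget}
Let $(x,y)$ be adjacent, let $z=z(x,y)$, and let $e\in\pi_x\setminus B_y$. Then $e$ is the link of an edge $ph$ of $H$ with $z_p=h$ and $z_h\ne p$.
\end{prop}

\begin{IEEEproof}
The left end of $e$ is marked and its right end is not.

Consider a star edge in block $j$, joining a copy of $w$ to a line through $w$. The copy is marked exactly when $y_j=w$. The line is marked exactly when it contains $y_j$. Since $y_j$ lies in the star, (S2) shows that this also means $y_j=w$. So $e$ is not a star edge.

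Every marked vertex is a copy of a star point or a line through a star point. All such vertices are used by links and star edges. So $e$ is not a remaining edge.

Thus $e$ is the link of some edge $ph$. Its left end is the line through $x_p$ in direction $h$, which contains $y_p$ exactly when $z_p=h$. Similarly, its right end is marked exactly when $z_h=p$.
\end{IEEEproof}

Let $\mu$ be the design of Proposition~\ref{prop:design}, and define
\[
\bA(x,y)=\begin{cases}\mu(z(x,y)),&(x,y)\text{ adjacent},\\0,&\text{otherwise}.\end{cases}
\]

\begin{prop}\label{prop:ranks}
We have $u(\bA)\ge(L-1)^M$, and for every edge $e$ of $G$,
\[
\rank_\QQ\bA_e\le\binom{M}{t}L^{M-t}.
\]
\end{prop}

\begin{IEEEproof}
The $M$ coordinates of $[L]^M$ are the pairs $(j,a)$ with $a\in N(j)$. Let $\bJ_{j,a}$ be the Kronecker product of the $L\times L$ all-ones matrix in coordinate $(j,a)$ with identity matrices in all other coordinates. These matrices commute. The product $\prod_j(\bJ_{j,z_j}-\bI)$ is the indicator matrix of the adjacent pairs with choice vector $z$. Hence
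\begin{equation}\label{eq:A}
\bA=\sum_z\mu(z)\prod_j(\bJ_{j,z_j}-\bI).
\end{equation}

For a prime $q$, let $W\subset\FF_q^L$ be the space of vectors whose entries sum to zero. Every $\bJ_{j,a}$ annihilates $W^{\otimes M}$. Since $\sum_z\mu(z)=1$, the matrix $\bA$ acts on $W^{\otimes M}$ as $\pm\bI$. Its rank modulo $q$ is therefore at least $(L-1)^M$, and (\ref{eq:u}) gives the first claim.

If $e$ does not join two different blocks, then $\bA_e=\boldsymbol{0}$ by Proposition~\ref{prop:gadget}. Suppose that $e$ joins the blocks of $p$ and $h$. Let $\bA^{ph}$ be the part of the sum (\ref{eq:A}) with $z_p=h$ and $z_h\ne p$. By Proposition~\ref{prop:gadget}, $\bA_e$ is also a submatrix of $\bA^{ph}$. Expanding the product gives
\[
\bA^{ph}=\sum_{Q,a}\pm\,\mu\{z_p=h,\ z_h\ne p,\ z_Q=a\}\prod_{j\in Q}\bJ_{j,a_j},
\]
where $Q$ ranges over node sets and $a$ over $\prod_{j\in Q}N(j)$.

By (\ref{eq:design}), all terms with $|Q|<t$ vanish. Each remaining term contains a product of $t$ distinct matrices $\bJ_{j,a}$ as a factor, so its rows lie in the row space of that product. There are $\binom Mt$ such products, and each has rank $L^{M-t}$. This gives the second claim.
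\end{IEEEproof}

Now take $L\ge2^{24}$. Since $M\le20m\le2^{21}t$, we have
\[
\binom Mt\le(2^{21}\mathrm{e})^t,\qquad
\Big(1-\frac1L\Big)^M\ge4^{-M/L}\ge4^{-t/8}.
\]
Also, $4^{1/8}\mathrm{e}<4$. Combining Theorem~\ref{thm:rank} with Proposition~\ref{prop:ranks}, we arrive at the following bound.

\begin{thm}\label{thm:param}
Let $t\ge1$, $L\ge2^{24}$, $m=40000(t+1)$, and $n\ge m(30L^{10}+10)$. Consider an abelian or linear scheme on the edges of $G$ in which every $\pi_x$ recovers the secret and every $B_y$ learns nothing. Then
\[
\sigma\ge\frac{(L-1)^M}{\binom MtL^{M-t}}\ge\Big(\frac{L}{2^{23}}\Big)^t.
\]
\end{thm}

\section{Applications of the Algebraic Approach}

We first complete the proof of the main result, and then draw two further consequences.

\subsection{The Cost of Perfect Matching}

\subsubsection{Lower bound}
Take $L=2^{24}$ and $C=40000(30L^{10}+10)$. For $n\ge4C$, let $t=\lfloor n/C\rfloor-1$. The hypotheses of Theorem~\ref{thm:param} on the parameters hold, and
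\[
t\ge\frac{n}{2C},\qquad m\ge\frac{20000\,n}{C}.
\]
Each $\pi_x$ is a perfect matching of $G$, and no $B_y$ has a matching larger than $n-m$. So the first part of Theorem~\ref{thm:main} holds with $\gamma=1/(2C)$, $\epsilon=20000/C$, and $D=11(c+10)$.

A scheme for perfect matching on $K_{n,n}$ restricts to one on the edges of $G$, so it obeys the same bound. The same is true of a scheme for perfect matching on the complete graph $K_{2n}$.

\subsubsection{Upper bound}\label{sec:upper}
We apply the construction of \cite{ISN87} to Hall's condition. Consider all pairs $(S,T)$ of a left vertex set and a right vertex set with $|S|=|T|+1$. There are $\binom{2n}{n-1}<4^n$ of them. Take one independent element of the chosen group or field for each pair, and let the secret be their sum. Give the element of $(S,T)$ to every edge that joins $S$ to a vertex outside $T$.

A perfect matching receives every element. By Hall's theorem, an edge set with no perfect matching misses at least one element, and so learns nothing. The cost is at most $n^24^n$. This completes the proof of Theorem~\ref{thm:main}.

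\subsection{Raz-Wigderson Revisited}

Over a field, the scheme just described is a monotone span program with at most $n^24^n$ rows. Together with Example~\ref{ex:linear} and Theorem~\ref{thm:main}, this yields the following.

\begin{thm}\label{thm:msp}
Over every field, the smallest monotone span program for perfect matching on $K_{n,n}$ has size $2^{\Theta(n)}$. The implied constants do not depend on the field.
\end{thm}

A monotone formula or a monotone switching network can be converted into a monotone span program of no larger size \cite{KW93}. Theorem~\ref{thm:msp} thus implies the bound $2^{\Omega(n)}$ for both models, and with it the $\Omega(n)$ depth bound of \cite{RW92}. The original proof of the latter uses the randomized communication complexity of disjointness, which plays no role here.

\subsection{An Example with Partial Privacy}

Suppose that all perfect matchings of $K_{n,n}$ must recover the secret, but that privacy is required only for edge sets in which some set of at most $s$ left vertices violates Hall's condition. Assume that $2^{21}\le s\le2^{-250}n$.

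Keeping only the pairs with $|S|\le s$ in Sec.~\ref{sec:upper} gives a scheme of cost $(n/s)^{O(s)}$. For a lower bound, take
\[
t=\lfloor s/2^{21}\rfloor,\qquad L=\lfloor\tfrac12(n/s)^{1/10}\rfloor.
\]
Then $L\ge2^{24}$ and $m\le s/20$, so $m(30L^{10}+10)\le n$. By (\ref{eq:hall}), each $B_y$ has a violating set of size at most $M\le2^{21}t\le s$. Theorem~\ref{thm:param} applies and gives $\sigma\ge(L/2^{23})^t=(n/s)^{\Omega(s)}$. The optimal cost of an abelian or linear scheme is therefore $(n/s)^{\Theta(s)}$.

\section{Conclusion}

We have shown that perfect matching on $K_{n,n}$ has cost $2^{\Theta(n)}$ for linear schemes over every field and for schemes over finite abelian groups, with no restriction on the length of the secret. The view of lattice partitions as modules, taken from \cite{FSK10}, reduced the problem to the Smith normal forms of one integer matrix and its submatrices. A gadget of points and lines then allowed us to build that matrix from a design for the pigeonhole principle. It remains open whether the bound extends to homomorphic schemes over nonabelian groups, whose entropy functions are more general \cite{Kha26}, and to unrestricted schemes.

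\begin{thebibliography}{99}

\bibitem{Sha79} A. Shamir, ``How to share a secret,'' \emph{Commun. ACM}, vol.~22, 1979.

\bibitem{Bla79} G. R. Blakley, ``Safeguarding cryptographic keys,'' in \emph{Proc. AFIPS National Computer Conf.}, 1979.

\bibitem{ISN87} M. Ito, A. Saito, and T. Nishizeki, ``Secret sharing scheme realizing general access structure,'' in \emph{Proc. IEEE Globecom}, 1987.

\bibitem{KW93} M. Karchmer and A. Wigderson, ``On span programs,'' in \emph{Proc. Structure in Complexity Theory}, 1993.

\bibitem{Bei11} A. Beimel, ``Secret-sharing schemes: A survey,'' in \emph{Proc. IWCC}, 2011.

\bibitem{Raz85} A. A. Razborov, ``Lower bounds on monotone complexity of the logical permanent,'' \emph{Math. Notes}, vol.~37, 1985.

\bibitem{CGRSS25} B. Cavalar, M. G\"o\"os, A. Riazanov, A. Sofronova, and D. Sokolov, ``Monotone circuit complexity of matching,'' preprint, 2025.

\bibitem{RW92} R. Raz and A. Wigderson, ``Monotone circuits for matching require linear depth,'' \emph{J. ACM}, vol.~39, 1992.

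\bibitem{BGW99} L. Babai, A. G\'al, and A. Wigderson, ``Superpolynomial lower bounds for monotone span programs,'' \emph{Combinatorica}, vol.~19, 1999.

\bibitem{PR18} T. Pitassi and R. Robere, ``Lifting Nullstellensatz to monotone span programs over any field,'' in \emph{Proc. STOC}, 2018.

\bibitem{JK21} A. Jafari and S. Khazaei, ``On abelian and homomorphic secret sharing schemes,'' \emph{J. Cryptology}, vol.~34, 2021.

\bibitem{FSK10} C. Feng, D. Silva, and F. R. Kschischang, ``An algebraic approach to physical-layer network coding,'' in \emph{Proc. IEEE ISIT}, 2010.

\bibitem{Csi97} L. Csirmaz, ``The size of a share must be large,'' \emph{J. Cryptology}, vol.~10, 1997.

\bibitem{Wil26} C. Williamson, ``Secret sharing at the Shannon ceiling,'' arXiv:2608.17047, 2026.

\bibitem{Raz90} A. A. Razborov, ``Applications of matrix methods to the theory of lower bounds in computational complexity,'' \emph{Combinatorica}, vol.~10, 1990.

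\bibitem{Gal01} A. G\'al, ``A characterization of span program size and improved lower bounds for monotone span programs,'' \emph{Comput. Complexity}, vol.~10, 2001.

\bibitem{BBPT14} A. Beimel, A. Ben-Efraim, C. Padr\'o, and I. Tyomkin, ``Multi-linear secret-sharing schemes,'' in \emph{Proc. TCC}, 2014.

\bibitem{RPRC16} R. Robere, T. Pitassi, B. Rossman, and S. A. Cook, ``Exponential lower bounds for monotone span programs,'' in \emph{Proc. FOCS}, 2016.

\bibitem{PR17} T. Pitassi and R. Robere, ``Strongly exponential lower bounds for monotone computation,'' in \emph{Proc. STOC}, 2017.

\bibitem{Bus98} S. R. Buss, ``Lower bounds on Nullstellensatz proofs via designs,'' in \emph{Proof Complexity and Feasible Arithmetics}. AMS, 1998.

\bibitem{dR20} S. F. de Rezende, O. Meir, J. Nordstr\"om, T. Pitassi, R. Robere, and M. Vinyals, ``Lifting with simple gadgets and applications to circuit and proof complexity,'' in \emph{Proc. FOCS}, 2020.

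\bibitem{DF04} D. S. Dummit and R. M. Foote, \emph{Abstract Algebra}, 3rd ed. Wiley, 2004.

\bibitem{AR03} M. Alekhnovich and A. A. Razborov, ``Lower bounds for polynomial calculus: Non-binomial case,'' \emph{Proc. Steklov Inst. Math.}, vol.~242, 2003.

\bibitem{MN15} M. Mik\v{s}a and J. Nordstr\"om, ``A generalized method for proving polynomial calculus degree lower bounds,'' in \emph{Proc. CCC}, 2015.

\bibitem{CGP25} J. Conneryd, Y. Ghannane, and S. Pang, ``Lower bounds for CSP hierarchies through ideal reduction,'' preprint, 2025.

\bibitem{FRR06} B. Felszeghy, B. R\'ath, and L. R\'onyai, ``The lex game and some applications,'' \emph{J. Symbolic Comput.}, vol.~41, 2006.

\bibitem{Kha26} S. Khazaei, ``Separating abelian and homomorphic entropy cones,'' arXiv:2608.09543, 2026.

\end{thebibliography}

\end{document}
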